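\documentclass[12pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cH}{\mathcal H}
\newcommand{\bt}{\mathbf t}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\der}{\mathrm{der}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ht}{Ht}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Equidistribution for families weighted by periods]{Decay of relative characters and equidistribution for families weighted by periods}
\author{Claude}
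\date{Autonomous unpublished manuscript}
\subjclass[2020]{11F70, 11F72, 22E50}

\begin{abstract}
We determine the distribution of Hecke eigenvalues in families of automorphic forms on a reductive group $G$, when each form is counted with the square of its period over an anisotropic subgroup $H$. The family is cut out by an irreducible representation of a compact adelic group, so the level, the depth and the weight at compact places may grow together. If $H$ is maximal, and for other pairs such as those of Gross and Prasad, the limit is the Plancherel measure of $H\backslash G$, with a power-saving error term. We deduce non-vanishing results and upper bounds for periods. The proof rests on an estimate for relative characters of compact groups which is uniform over the completions of the base field.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Counting with periods}
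We first describe the counting problem. Let $G$ be a non-commutative connected reductive group over a number field $F$ with adele ring $\A$. Let $H\subset G$ be a closed $F$-subgroup of positive dimension such that $[H]:=H(F)\backslash H(\A)$ is compact. It need not be connected or reductive. For a unitary character $\chi$ of $H(\A)$ trivial on $H(F)$, the period of an automorphic form $\psi$ is
\[
\cP(\psi):=\int_{[H]}\psi(h)\overline{\chi(h)}\,dh .
\]
If the members of a large family are counted with their multiplicities, their components at a place $v$ equidistribute for the Plancherel measure of $G(F_v)$, see \cite{ST16,KST20}. If they are counted with the weights $|\cP(\psi)|^2$, one expects the Plancherel measure of $H(F_v)\backslash G(F_v)$ instead. This is what the period conjecture of Sakellaridis--Venkatesh \cite[\S17]{SV17} suggests on average.

So far the expectation has been confirmed for particular periods and particular ways of enlarging the family. Central values and toric periods in rank one were treated by Royer \cite{Roy00}, Ramakrishnan--Rogawski \cite{RR05} and Feigon--Whitehouse \cite{FW09}. For Fourier coefficients on $\mathrm{GL}_3$ and on symplectic groups see \cite{BBR14,KoST12,KL19,Com24}. Michel--Ramakrishnan--Yang \cite{MRY23} treated $\mathrm U(2,1)\times \mathrm U(1,1)$ in the level aspect. In arbitrary rank, Brumley--Marshall \cite{BM20} estimated mean squares of certain symmetric periods of Maass forms of large eigenvalue. Gan--Gross--Prasad periods were averaged by Nelson--Venkatesh \cite{NV21} and bounded by Nelson and Hu--Nelson \cite{Nel23,HN23}, under genericity conditions on the local parameters. The recent preprint \cite{Pre26} obtains a period-weighted limit for definite orthogonal groups by moving the subgroup.

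Our goal is a theorem which needs no case-by-case analysis of $(G,H)$, no genericity of the local parameters, and no choice between the level and depth aspects. To our knowledge no such result was available, even without an error term.

\subsection{Quantitative equidistribution}\label{s:setup}
Fix a closed embedding $G\subset\SL_N$. Fix a finite set of places $S_0$, possibly empty, containing the archimedean $v$ at which $G(F_v)$ is not compact, and a function $f_0\in C_c^\infty(G(F_{S_0}))$. For $v\notin S_0$ fix a compact open subgroup $K_v\subset G(F_v)$, equal to $G(F_v)\cap\SL_N(\cO_v)$ for almost all $v$. Put $K:=\prod_{v\notin S_0}K_v$ and $K_H:=K\cap H(\A)$. We take product Haar measures for which $K_v$, $K_v\cap H(F_v)$ and $[H]$ have volume one.

The family is cut out by a continuous irreducible representation $\tau=\otimes_v\tau_v$ of $K$. Let $e_\tau$ be the function $\dim\tau\cdot\overline{\tr\tau}$ on $K$, extended by zero. We call $\tau$ \emph{cuspidal} if $G$ is anisotropic, or if $e_{\tau_u}$ is a supercusp form on $G(F_u)$ for some finite place $u$. The latter holds when $\tau_u$ compactly induces to a supercuspidal representation. The weight of a cuspidal automorphic representation $\pi$ is
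\[
w(\pi):=\sum_\psi|\cP(R(f_0\otimes e_\tau)\psi)|^2,
\]
where $R$ is right translation and $\psi$ runs over an orthonormal basis of the $\pi$-isotypic part of the cuspidal spectrum. Let $m(\tau,\chi)$ be the multiplicity of $\chi|_{K_H}$ in $\tau$. We always assume $m(\tau,\chi)>0$, since otherwise all weights vanish. Put
\[
I(\chi):=\int_{H(F_{S_0})}(f_0*f_0^*)(h)\chi(h)\,dh\ \ge0 .
\]
For a given $\chi$ this is positive for suitable $f_0$.

Let $T$ be a finite set of finite places outside $S_0$ at which $K_v$ is hyperspecial and $\tau_v$ is trivial. For $\phi$ in the spherical Hecke algebra $\cH_T$ of $G(F_T)$, write
\[
\hat\phi(\pi):=\tr\pi_T(\phi),\qquad Q(\phi):=\prod_{v\in T}\max_{g\in\supp\phi}\|g_v\|_v ,
\]
where $\|g\|_v:=\max_{i,j}(1,|g_{ij}|_v)$. Let $\Phi\in L^2(H(F_T)\backslash G(F_T),\chi)$ be supported on $H(F_T)K_T$ with $\Phi(hk)=\chi(h)$. The \emph{relative Plancherel measure} $\mu_T=\otimes_{v\in T}\mu_v$ is the spectral measure of $\Phi/\|\Phi\|$. It is the probability measure on the unramified unitary dual with
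\begin{equation}\label{e:mu}
\mu_T(\hat\phi)=\frac{\langle R(\phi)\Phi,\Phi\rangle}{\|\Phi\|^2}=\int_{H(F_T)}\phi(h)\chi(h)\,dh .
\end{equation}
Sakellaridis \cite{Sak13} has computed it for many spherical varieties.

We need two conditions. The first only removes the symmetries of the period:
\begin{enumerate}
\item[(N)] if $\gamma\in G(F)\setminus H(F)$ normalizes $H^\circ$, then it does not fix $\chi|_{H^\circ(\A)}$.
\end{enumerate}
It holds for all $\chi$ when $H$ is the normalizer of its identity component $H^\circ$. For the second, let $L_\gamma$ be the algebraic group generated by $H^\circ$ and $\gamma H^\circ\gamma^{-1}$, and let $G_1,\dots,G_s$ be the $F$-simple factors of $G^{\der}$. We say that $(G,H)$ is \emph{primitive} if $L_\gamma$ contains some $G_i$ whenever $\gamma\in G(F)$ does not normalize $H^\circ$.

The irreducible constituents of $\tau$ under $K\cap G_i(\A)$ have a common dimension. Let $d(\tau)$ be the least of these $s$ numbers. If $G$ is $F$-simple, then $d(\tau)=\dim\tau$.

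\begin{thm}\label{t:main}
Suppose that $(G,H)$ is primitive. There are $\delta,A>0$, depending only on $H\subset G\subset\SL_N$, such that
\[
\sum_\pi w(\pi)\hat\phi(\pi)=m(\tau,\chi)\dim\tau\cdot\Big(I(\chi)\,\mu_T(\hat\phi)+O\big(\|\phi\|_\infty\,Q(\phi)^A\,d(\tau)^{-\delta}\big)\Big)
\]
for every $\chi$ satisfying {\rm(N)}, every cuspidal $\tau$ and every $\phi\in\cH_T$. The implied constant does not depend on $\tau$, $\chi$, $T$ or $\phi$.
\end{thm}

Thus, for fixed $\chi$ with $I(\chi)>0$, the components $\pi_T$ weighted by $w(\pi)$ equidistribute for $\mu_T$ along any sequence with $d(\tau)\to\infty$. The dimension may grow at compact real places, at a fixed prime, through a varying set of primes, or in all these ways at once. Theorem~\ref{t:general} is a version in which neither primitivity nor cuspidality is assumed.

\begin{ex}
If $H^\circ$ is maximal among the proper connected $F$-subgroups of $G$, the pair is primitive. For $H^\circ$ anisotropic this covers orthogonal periods on $\PGL_n$, unitary periods on $\PGL_n$ over a quadratic extension, $\SO_n\subset\SO_{n+1}$ and $G_2\subset\SO_7$. The smallest case is a non-split torus $H$ in an inner form of $\PGL_2$. There (N) says that $\chi^2\ne1$, and Waldspurger's formula expresses $w(\pi)$ through a central $L$-value.
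\end{ex}

\begin{ex}\label{ex:GP}
Let $W\subset V$ be quadratic spaces with $W$ anisotropic and $\dim V-1=\dim W\ge3$. Let $G=\SO(V)\times\SO(W)$, and let $H$ be the product of the centre and the diagonal $\SO(W)$. Then $H$ is the normalizer of $H^\circ$. If $L\supsetneq H^\circ$ is connected, the identity component $M$ of $L\cap\SO(V)$ is non-trivial and is normal in the first projection of $L$. That projection is $\SO(V)$ or $\SO(W)$. Accordingly $M\times1$ or $1\times M$ is a normal subgroup of $G$ inside $L$, so the pair is primitive. The conjecture of Ichino--Ikeda \cite{II10} relates the weights to the values $L(\frac12,\pi_1\times\pi_2)$.
\end{ex}

\subsection{Distinguished representations}
Suppose that $G$ is $F$-simple, and let $\sigma$ be a supercuspidal representation compactly induced from $\tau_u$. Then $\pi_u$ contains $\tau_u$ exactly when $\pi_u\simeq\sigma$, and $\dim\tau_u$ is the formal degree of $\sigma$. Take the other $\tau_v$ trivial and fix $\chi$ with $I(\chi)>0$. If $m(\tau,\chi)>0$ and the formal degree is large, Theorem~\ref{t:main} produces a cusp form with component $\sigma$ and non-zero period which is $K_v$-invariant at every other $v\notin S_0$. The Poincar\'e series of Prasad--Schulze-Pillot \cite{PSP08} globalize any distinguished supercuspidal, but leave one place uncontrolled. Here no place is lost when $G$ is compact at infinity.

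The polynomial dependence on $\phi$ gives more. For $\chi=1$, Corollary~\ref{c:count} shows that at least a power of $d(\tau)$ members of the family have a non-zero period. It also gives a power saving over the trivial bound for each single period when $\mu_v$ has tempered support, as it does in Example~\ref{ex:GP}.

\subsection{Asymptotic behavior of relative characters}
Let $P$ be the projection of $\tau$ onto the $\chi$-eigenspace of $K_H$. The geometric side of the relative trace formula involves the relative character $\tr(P\tau(k)P)$ at points $k\in H(\A)\gamma H(\A)$. We need to save a power of $d(\tau)$ over its value at $k=1$, while losing at most a power of the height of $\gamma$. Such a reduction is used for unweighted families by Shin--Templier \cite{ST16} and by Kim--Shin--Templier \cite{KST20}, who obtain the saving for orbital integrals of tame supercuspidal coefficients.

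Our estimate, Theorem~\ref{t:local}, uses no description of $\tau$. If $\|P\tau(k)P\|$ is large, some vector survives repeated averaging over $H$ and $kHk^{-1}$. After a bounded number of steps this averaging has spread over an open part of the group which they generate, where Schur orthogonality forces matrix coefficients to be small. That convolution smooths such measures is an idea of Ragozin \cite{Rag74} for compact Lie groups. See Ricci--Stein \cite{RS88} for quantitative versions and Glazer--Hendel \cite{GH19} for algebraic ones. What we have to supply is a version uniform in the place and in $\gamma$, although the group $L_\gamma$ moves with $\gamma$. This is Proposition~\ref{p:spread}, which is proved in Section~\ref{s:proof}.

\subsection{Notation}
Absolute values $|\cdot|_v$ are normalized, and $q_v$ is the size of the residue field. The additive measure on $F_v$ gives $\cO_v$ volume one, or is Lebesgue measure. We put $\Ht(\gamma):=\prod_v\|\gamma\|_v$ for $\gamma\in G(F)$, and $f^*(g):=\overline{f(g^{-1})}$. For a measure $\lambda$, we write $\check\lambda$ for its image under inversion and ${}^\gamma\lambda$ for its image under $x\mapsto\gamma x\gamma^{-1}$.

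\section{Relative characters of compact groups}

\subsection{A uniform bound}
Since $[H]$ is compact, we may fix compact sets $\Omega_v\subset H(F_v)$, equal to $K_v\cap H(F_v)$ for almost all $v$, whose product contains a measurable fundamental domain $\Omega$ for $H(F)$.

Let $v\notin S_0$, and let $P_v\neq0$ be the orthogonal projection of $\tau_v$ onto the $\chi_v$-eigenspace of $K_v\cap H(F_v)$. For an $F_v$-subgroup $L$ of $G$, consider the representation of $K_v\cap L(F_v)$ generated by the image of $P_v$. We denote by $d_v(L)$ the least dimension of its irreducible constituents.

\begin{thm}\label{t:local}
There are constants $C_0\ge1$ and $A_0,\delta_0>0$, and for each $\gamma\in G(F)$ an element $c(\gamma)\in F^\times$ with
\begin{equation}\label{e:height}
\prod_v\max(1,|c(\gamma)|_v^{-1})\ll\Ht(\gamma)^{A_0},
\end{equation}
such that the following holds for all $v\notin S_0$, $\tau_v$ and $\chi_v$. If $h_1,h_2\in\Omega_v$ and $k:=h_1^{-1}\gamma h_2$ lies in $K_v$, then
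\[
\|P_v\tau_v(k)P_v\|\le C_0\max(1,|c(\gamma)|_v^{-1})\,d_v(h_1^{-1}L_\gamma h_1)^{-\delta_0}.
\]
The exponents $A_0$ and $\delta_0$ depend only on $H\subset G\subset\SL_N$.
\end{thm}

We deduce the theorem from a statement about measures, in which representations do not appear. Put $r:=\dim G$.

\begin{prop}\label{p:spread}
There are $C\ge1$ and $0<\kappa\le1$, elements $c(\gamma)\in F^\times$ satisfying \eqref{e:height}, and for each $v\notin S_0$ a probability measure $\lambda_v$ on $H^\circ(F_v)\cap\bigcap_{h\in\Omega_v}hK_vh^{-1}$, with the following property. Let $h_1,h_2\in\Omega_v$ with $h_1^{-1}\gamma h_2\in K_v$. Then
\[
\nu:=(\lambda_v*\check\lambda_v*{}^\gamma\lambda_v*{}^\gamma\check\lambda_v)^{*r}
\]
is supported on $\Lambda:=L_\gamma(F_v)\cap h_1K_vh_1^{-1}$, and
\[
\int\xi\,d\nu\le C\Big(\frac{\eta}{|c(\gamma)|_v}\Big)^{\kappa}+\frac C\eta\int_\Lambda\xi(x)\,dx
\]
for every $\eta>0$ and every continuous $\xi:\Lambda\to[0,1]$. Here $dx$ is the Haar probability measure of $\Lambda$. The exponents $\kappa$ and $A_0$ depend only on $H\subset G\subset\SL_N$.
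\end{prop}

\begin{proof}[Proof of Theorem~\ref{t:local}]
We drop the index $v$. Put $\beta:=\|P\tau(k)P\|$ and $P':=\tau(k)P\tau(k)^{-1}$. As $\|PP'P\|=\beta^2$, there is a unit vector $w=Pw$ with $\langle P'w,w\rangle=\beta^2$.

For $i=1,2$ let
\[
U_i:=\int\overline{\chi(a)}\,\tau(h_i^{-1}ah_i)\,d\lambda(a).
\]
The elements $h_i^{-1}ah_i$ lie in $K\cap H$, and $\chi(h_i^{-1}ah_i)=\chi(a)$. Hence $U_i$ commutes with $P$ and is the identity on its image. It follows that
\[
X:=U_1U_1^*\ge P,\qquad Y:=\tau(k)U_2U_2^*\tau(k)^{-1}\ge P',\qquad X^{1/2}w=w .
\]
The operator $Z:=X^{1/2}YX^{1/2}$ is positive semidefinite, and $\langle Zw,w\rangle=\langle Yw,w\rangle\ge\beta^2$. By Jensen's inequality,
\[
\beta^{2r}\le\langle Z^rw,w\rangle=\langle(XY)^rw,w\rangle .
\]
Now $kh_2^{-1}ah_2k^{-1}=h_1^{-1}\gamma a\gamma^{-1}h_1$. Expanding $(XY)^r$ and discarding the values of $\chi$, we obtain
\[
\beta^{2r}\le\int\xi\,d\nu,\qquad\xi(x):=|\langle\tau(h_1^{-1}xh_1)w,w\rangle| .
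\]

Write $d:=d_v(h_1^{-1}L_\gamma h_1)$. On $\Lambda$ the matrix coefficient of $w$ has the form $\sum_\rho\tr(\rho(x)B_\rho)$. Here the $\rho$ are distinct irreducible representations of dimension at least $d$, the operators $B_\rho$ are positive semidefinite, and $\sum_\rho\tr B_\rho=1$. Schur orthogonality gives
\[
\int_\Lambda\xi(x)^2\,dx=\sum_\rho\frac{\tr B_\rho^2}{\dim\rho}\le\frac1d .
\]
So $\int_\Lambda\xi\le d^{-1/2}$, and Proposition~\ref{p:spread} with $\eta=d^{-1/4}$ yields
\[
\beta^{2r}\le2C\max(1,|c(\gamma)|_v^{-1})\,d^{-\kappa/4}.
\]
The theorem follows with $\delta_0=\kappa/(8r)$.
\end{proof}

\subsection{Primitive pairs}
The total saving provided by Theorem~\ref{t:local} is
\[
E(\tau,\chi):=\sup_{\gamma,h}\ \prod_{v\notin S_0}\min\big(1,\,C_0\,d_v(h_v^{-1}L_\gamma h_v)^{-\delta_0}\big),
\]
where $h\in\Omega$ and $\gamma$ runs over the elements of $G(F)$ which do not normalize $H^\circ$.

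\begin{lem}\label{l:primitive}
If $(G,H)$ is primitive, then $E(\tau,\chi)\ll d(\tau)^{-\delta_0/2}$.
\end{lem}

\begin{proof}
Given $\gamma$, choose $G_i\subset L_\gamma$. Let $d_{i,v}$ be the common dimension of the irreducible constituents of $\tau_v$ under the normal subgroup $K_{i,v}:=K_v\cap G_i(F_v)$. Since $G_i$ is normal in $G$, we have $d_v(h_v^{-1}L_\gamma h_v)\ge d_{i,v}$. Also $\prod_vd_{i,v}\ge d(\tau)$.

Put $D_0:=C_0^{2/\delta_0}$. The factor at $v$ is always at most $C_0d_{i,v}^{-\delta_0/2}$. It is at most $d_{i,v}^{-\delta_0/2}$ if $d_{i,v}=1$ or $d_{i,v}\ge D_0$. It is therefore enough to show that, outside a fixed finite set of places, an irreducible representation of $K_{i,v}$ of dimension less than $D_0$ is a character.

For almost all $v$ the group $K_{i,v}$ is hyperspecial. Let $K^+$ be the image in it of the $\cO_v$-points of the simply connected cover of $G_i$, and let $p$ be the residue characteristic. For $p$ large, $K^+$ is normal with abelian quotient, is topologically perfect, and is generated by its pro-$p$ subgroups. By Jordan's theorem, the finite image of $K^+$ in a representation of dimension less than $D_0$ has an abelian normal subgroup of index bounded in terms of $D_0$. Once $p$ exceeds this bound the image is abelian, hence trivial. The representation then factors through $K_{i,v}/K^+$.
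\end{proof}

\section{Proof of Proposition~\ref{p:spread}}\label{s:proof}

In this section $v\notin S_0$, so $F_v$ is non-archimedean or real. All implied constants are independent of $v$, $\gamma$, $h_1$ and $h_2$. We start with two standard estimates, which we prove in order to exhibit this uniformity.

\begin{lem}\label{l:sublevel}
For $M,e\ge1$ there are $C\geq1$ and $0<\kappa\le1$, independent of $v$, with the following property. Let $p\ne0$ be a polynomial over $F_v$ in $M$ variables, of degree at most $e$, and let $\|p\|$ be the largest absolute value of its coefficients. Then for all $\epsilon>0$,
\[
\vol\{t\in F_v^M:\ \max_j|t_j|_v\le1,\ |p(t)|_v<\epsilon\|p\|\}\le C\epsilon^\kappa .
\]
\end{lem}

\begin{proof}
Let $M=1$, and factor $p=a\prod(t-\alpha)$ over an algebraic closure. We have $\|p\|\le2^e|a|\prod\max(1,|\alpha|)$. Let $0<\rho\le1$. If $|t|\le1$ and $t$ is at distance more than $\rho$ from every root, then $|t-\alpha|\ge\frac\rho2\max(1,|\alpha|)$ for each $\alpha$. Hence $|p(t)|\ge(\rho/4)^e\|p\|$. The excluded $t$ have volume at most $2e\rho$, which settles this case.

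For $M>1$, regard $p$ as a polynomial in $t_M$. One of its coefficients is a polynomial $p_1(t_1,\dots,t_{M-1})$ with $\|p_1\|=\|p\|$. Induction bounds the volume of the set where $|p_1|<\epsilon^{1/2}\|p\|$. On the complement we apply the case $M=1$, with $\epsilon^{1/2}$ in place of $\epsilon$.
\end{proof}

For a set $J$ of matrix positions, let $dx_J$ be the wedge product of the differentials of the corresponding entries.

\begin{lem}\label{l:haar}
Let $L\subset\SL_N$ be a connected $F_v$-subgroup of dimension $\ell\geq1$, whose degree as a subvariety of affine $N^2$-space is at most $e$. Let $\Lambda$ be a compact open subgroup of $L(F_v)$ on which $\|x\|_v\le R_0$. If $|J|=\ell$ and $\xi\ge0$ is continuous, then
\[
\int_\Lambda\xi\,|dx_J|_v\le C(N,e,R_0)\int_\Lambda\xi(x)\,dx .
\]
\end{lem}

\begin{proof}
Consider the measure $\omega:=\sum_{|J|=\ell}|dx_J|_v$ on $\Lambda$. The projection to the coordinates in $J$ maps $\Lambda$ into a box of volume at most $(2R_0)^\ell$. A point at which $dx_J\neq0$ is isolated in its fibre, so by B\'ezout's theorem each fibre has at most $e$ such points. Changing variables gives $\omega(\Lambda)\ll1$.

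Left translation by $y\in\Lambda$ is a linear map whose coefficients, and those of its inverse, are bounded by $R_0$. It therefore changes $\omega$ by a factor bounded above and below. Averaging over $y$, we find
\[
\int_\Lambda\xi\,d\omega\ll\int_\Lambda\int_\Lambda\xi(yx)\,d\omega(x)\,dy=\omega(\Lambda)\int_\Lambda\xi(y)\,dy .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:spread}]
There are four steps.

\smallskip
(1) \emph{The measures $\lambda_v$.}
A connected linear algebraic group over $F$ is unirational \cite[Thm.~18.2]{Bor91}. After translating, we obtain a dominant rational map $u$ from affine $n$-space to $H^\circ$ with $u(0)=1$. Its entries lie in $F[t][1/D]$ for a polynomial $D$ with $D(0)=1$.

Choose a finite set $S_1$ containing $S_0$ and the archimedean places, so large that for $v\notin S_1$ we have
\[
\Omega_v\subset K_v=G(F_v)\cap\SL_N(\cO_v),\qquad q_v\ge2\deg D,\qquad D\in\cO_v[t],
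\]
and the entries of $u$ lie in $\cO_v[t][1/D]$. For such $v$ put $B_v:=\{t\in\cO_v^n:|D(t)|_v=1\}$. The reduction of $D$ is non-zero, so $\vol B_v\ge1-\deg D/q_v\ge\frac12$.

For $v\in S_1\setminus S_0$, the set $\bigcap_{h\in\Omega_v}hK_vh^{-1}$ is a neighbourhood of $1$, because $\Omega_v$ is compact. Let $B_v$ be a ball around $0$, of radius at most one, on which $\frac12\le|D|_v\le2$ and which $u$ maps into this neighbourhood.

In both cases let $\lambda_v$ be the image under $u$ of the uniform probability measure on $B_v$. It has the required support, and $\vol B_v\gg1$. The measure $\nu$ is supported on $\Lambda$, since $\gamma h_2K_vh_2^{-1}\gamma^{-1}=h_1K_vh_1^{-1}$.

\smallskip
(2) \emph{The product map.}
Put $M:=4rn$. For $\bt=(t_1,\dots,t_{4r})$ in affine $M$-space and $g\in G$, define
\[
\Psi_g(\bt):=\prod_{j=0}^{r-1}u(t_{4j+1})u(t_{4j+2})^{-1}\cdot g\,u(t_{4j+3})u(t_{4j+4})^{-1}g^{-1},\qquad\mathbf D(\bt):=\prod_{j=1}^{4r}D(t_j).
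\]
Inversion is polynomial on $\SL_N$, so the entries of $\Psi_g(\bt)$ are polynomials in $g$, $\bt$ and $1/\mathbf D$. The measure $\nu$ is the image under $\Psi_\gamma$ of the uniform probability measure on $B_v^{4r}$.

The Zariski closures of the sets $(H^\circ\cdot\gamma H^\circ\gamma^{-1})^j$ form an increasing sequence of irreducible varieties. It is constant as soon as two consecutive terms agree, hence for $j\ge r$. Its last term is closed under multiplication, so it is the connected group $L_\gamma$. Thus $\Psi_\gamma$ is a dominant rational map to $L_\gamma$.

Let $\ell:=\dim L_\gamma$. A generic affine subspace of codimension $\ell$ meets $L_\gamma$ in $\deg L_\gamma$ points, all in the image of $\Psi_\gamma$. Their preimage has at least that many irreducible components. It is cut out in $\{\mathbf D\neq0\}$ by $\ell$ equations of bounded degree. By B\'ezout's theorem,
\begin{equation}\label{e:degree}
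\deg L_\gamma\ll1 .
\end{equation}

\smallskip
(3) \emph{The element $c(\gamma)$.}
As the characteristic is zero, the differential of $\Psi_\gamma$ has generic rank $\ell$. Choose a set $\mathcal I$ of $\ell$ scalar variables and a set $J$ of $\ell$ matrix positions for which the Jacobian minor is not identically zero. Write this minor as $\Delta_{\mathcal I,J}(\gamma,\bt)/\mathbf D(\bt)^{b}$. Here $b$ is a fixed integer, and $\Delta_{\mathcal I,J}$ belongs to a finite list of polynomials over $F$ which does not depend on $\gamma$.

Let $c(\gamma)$ be a non-zero coefficient of the polynomial $\Delta:=\Delta_{\mathcal I,J}(\gamma,\cdot)$. It is the value at $\gamma$ of one of finitely many polynomials. The product formula gives
\[
\prod_v\max(1,|c(\gamma)|_v^{-1})=\prod_v\max(1,|c(\gamma)|_v)\ll\Ht(\gamma)^{A_0},
\]
where $A_0$ bounds their degrees. This is \eqref{e:height}.

\smallskip
(4) \emph{The estimate.}
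We split $B_v^{4r}$ according to whether $|\Delta|_v<\eta$ or not. Since $\|\Delta\|\ge|c(\gamma)|_v$, Lemma~\ref{l:sublevel} shows that the first part has volume $O((\eta/|c(\gamma)|_v)^\kappa)$.

Fix the variables outside $\mathcal I$, and let $\mathcal E$ be the corresponding slice of the second part. On $\mathcal E$ the form $dx_J$ pulls back under $\Psi_\gamma$ to $\Delta\mathbf D^{-b}\,dt_{\mathcal I}$, and $|\Delta\mathbf D^{-b}|_v\gg\eta$. In particular $\Psi_\gamma$ is a local analytic isomorphism into $L_\gamma(F_v)$ at each point of $\mathcal E$. Its fibres in $\mathcal E$ consist of isolated solutions of $\ell$ equations of bounded degree, so they have bounded cardinality. Therefore
\[
\int_{\mathcal E}\xi(\Psi_\gamma(\bt))\,dt_{\mathcal I}\ll\frac1\eta\int_\Lambda\xi\,|dx_J|_v\ll\frac1\eta\int_\Lambda\xi(x)\,dx .
\]
The last step is Lemma~\ref{l:haar}. Its constant is uniform by \eqref{e:degree}, and because $\Lambda\subset\Omega_vK_v\Omega_v^{-1}$, where we can take $R_0=1$ for $v\notin S_1$. We conclude by integrating over the remaining variables and dividing by $\vol(B_v)^{4r}\gg1$.
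\end{proof}

\section{Relative Plancherel equidistribution with error terms}

\subsection{The relative trace formula}
For $f\in C_c^\infty(G(\A))$ let $\mathcal K_f(x,y):=\sum_{\gamma\in G(F)}f(x^{-1}\gamma y)$ be the kernel of $R(f)$. Put $f':=f_0\otimes e_\tau$ and
\[
\Theta(y):=\int_{[H]}\overline{\mathcal K_{f'}(h,y)}\,\chi(h)\,dh .
\]
This function is continuous with compact support on $G(F)\backslash G(\A)$, and $\cP(R(f')\psi)=\langle\psi,\Theta\rangle$ for every square-integrable $\psi$. For $\phi\in\cH_T$ set $f:=f'*\phi*f'^*$. Composing kernels, we get
\begin{equation}\label{e:rtf}
\mathcal J(\phi):=\langle R(\phi)\Theta,\Theta\rangle=\int_{[H]}\int_{[H]}\mathcal K_f(h_1,h_2)\,\overline{\chi(h_1)}\chi(h_2)\,dh_1\,dh_2 .
\end{equation}
The function $f$ is the product of $f_0*f_0^*$, of $\phi$, and of the $e_{\tau_v}$ for $v\notin S_0\cup T$.

\begin{lem}\label{l:spectral}
If $\tau$ is cuspidal, then $\mathcal J(\phi)=\sum_\pi w(\pi)\hat\phi(\pi)$, and the sum converges absolutely.
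\end{lem}

\begin{proof}
Condition (N) forces the connected centre of $G$ to lie in $H$. So this torus is anisotropic and the cuspidal spectrum is discrete. We have $\Theta=R(e_\tau)\Theta$, hence $\Theta$ is cuspidal and $K_T$-invariant. Its $\pi$-isotypic component has squared norm $w(\pi)$, and $R(\phi)$ acts on that component by $\hat\phi(\pi)$, which is at most $\|\phi\|_1$ in absolute value.
\end{proof}

\subsection{Bounds on the geometric terms}

\begin{thm}\label{t:general}
Let $(G,H)$ be any pair with $[H]$ compact, and let $\chi$ satisfy {\rm(N)}. With $A:=A_0+2N^2$, we have for every $\tau$ and every $\phi\in\cH_T$
\[
\mathcal J(\phi)=m(\tau,\chi)\dim\tau\cdot\Big(I(\chi)\mu_T(\hat\phi)+O\big(\|\phi\|_\infty\,Q(\phi)^A\,E(\tau,\chi)\big)\Big).
\]
The implied constant does not depend on $\tau$, $\chi$, $T$ or $\phi$.
\end{thm}

\begin{proof}
We divide the sum over $\gamma$ in \eqref{e:rtf} into three parts, each stable under left and right multiplication by $H(F)$.

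\smallskip
\emph{The terms $\gamma\in H(F)$.} They unfold to $\int_{H(\A)}f(h)\chi(h)\,dh$. This integral factors over the places, and by \eqref{e:mu} it is the main term.

\smallskip
\emph{The other terms which normalize $H^\circ$.} The integral over $[H]$ is unchanged if we first average on the left over $[H^\circ]$. After doing so in both variables, a coset $\gamma H^\circ(F)$ contributes to the integrand a multiple of
\[
\int_{[H^\circ]}\int_{H^\circ(\A)}f(h_1^{-1}b_1^{-1}\gamma b_2h_2)\,\overline{\chi(b_1)}\chi(b_2)\,db_2\,db_1 .
\]
The substitution $b_2\mapsto\gamma^{-1}b_1\gamma b_2$ splits off the factor $\int_{[H^\circ]}\overline{\chi(b_1)}\chi(\gamma^{-1}b_1\gamma)\,db_1$. It is zero by (N).

\smallskip
\emph{The terms which do not normalize $H^\circ$.} The measure on $[H]$ is invariant under right translation by $K_H$. We may therefore replace $f$ by
\[
f^\natural(g):=\int_{K_H}\int_{K_H}f(k_1^{-1}gk_2)\,\overline{\chi(k_1)}\chi(k_2)\,dk_1\,dk_2 .
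\]
At $v\in T$ nothing changes, because $m(\tau,\chi)>0$ makes $\chi_v$ trivial on $K_v\cap H(F_v)$. At $v\notin S_0\cup T$ the new factor is supported on $K_v$, and
\[
|f_v^\natural(k)|=\dim\tau_v\,|\tr(P_v\tau_v(k)P_v)|\le\dim\tau_v\cdot\operatorname{rank}P_v\cdot\|P_v\tau_v(k)P_v\| .
\]
The last norm is at most one, and is also bounded by Theorem~\ref{t:local}. Multiplying over $v$ and using \eqref{e:height}, we obtain for $h_1,h_2\in\Omega$
\[
|f^\natural(h_1^{-1}\gamma h_2)|\ll m(\tau,\chi)\dim\tau\cdot\|\phi\|_\infty\,\Ht(\gamma)^{A_0}\,E(\tau,\chi).
\]
The left side vanishes unless $\Ht(\gamma)\ll Q(\phi)$. The number of $x\in F$ with $\prod_v\max(1,|x|_v)\le X$ is $O(X^2)$ by \cite{Sch79}. So only $O(Q(\phi)^{2N^2})$ elements $\gamma$ occur. Summing over them and integrating over $\Omega\times\Omega$ gives the error term.
\end{proof}

\subsection{Equidistribution results}
Theorem~\ref{t:main} follows, with $\delta=\delta_0/2$, from Theorem~\ref{t:general} and Lemmas~\ref{l:primitive} and~\ref{l:spectral}.

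For the two corollaries, assume that $(G,H)$ is primitive and that $\tau$ is cuspidal. Fix $\chi$ satisfying (N) with $I(\chi)>0$. Then $W:=\sum_\pi w(\pi)$ satisfies $W\asymp m(\tau,\chi)\dim\tau$ for $d(\tau)$ large. Let $\mathbb E$ denote the average with weights $w(\pi)/W$. Since $|\mu_T(\hat\phi)|\le\|\phi\|_1$, we have
\begin{equation}\label{e:E}
\mathbb E(\hat\phi)=\mu_T(\hat\phi)+O\big((\|\phi\|_1+\|\phi\|_\infty Q(\phi)^A)\,d(\tau)^{-\delta}\big).
\end{equation}

\begin{cor}
Fix $T$, and let $d(\tau)\to\infty$ with $\tau_v$ trivial for $v\in T$.
\begin{enumerate}[(i)]
\item The measures $W^{-1}\sum_\pi w(\pi)\delta_{\pi_T}$ converge weakly to $\mu_T$.
\item A closed subset $\mathcal Z$ of the unramified unitary dual which is disjoint from $\supp\mu_T$ has mass $O(d(\tau)^{-\varrho})$, for some $\varrho>0$ depending on $\mathcal Z$.
\end{enumerate}
\end{cor}

\begin{proof}
The unramified unitary dual is compact, and the functions $\hat\phi$ are uniformly dense in its continuous functions by the Stone--Weierstrass theorem. This gives (i). For (ii) we use the high moment argument of \cite[\S1.3]{KST20}. Choose $\phi$ with $|\hat\phi|\le1$ on $\supp\mu_T$ and $|\hat\phi|\ge2$ on $\mathcal Z$. Applying \eqref{e:E} to $(\phi*\phi^*)^{*j}$ bounds the mass of $\mathcal Z$ by $4^{-j}(1+O(C_\phi^jd(\tau)^{-\delta}))$. Take $j$ to be a small multiple of $\log d(\tau)$.
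\end{proof}

\begin{cor}\label{c:count}
Suppose that $\chi=1$ and $G^{\der}\not\subset H$. There is $\eta>0$ such that the following holds whenever $d(\tau)$ is large and $\tau_v$ is non-trivial for at most $d(\tau)^\eta$ places.
\begin{enumerate}[(i)]
\item At least $d(\tau)^\eta$ pairwise non-isomorphic $\pi$ have $w(\pi)>0$.
\item If $\mu_v$ is supported on tempered representations for almost all $v$, then
\[
w(\pi)\ll m(\tau,\chi)\dim\tau\cdot d(\tau)^{-\eta}\qquad\text{for every }\pi .
\]
\end{enumerate}
\end{cor}

\begin{proof}
Fix a maximal $F$-torus of $G$, and a finite symmetric generating set $\Sigma$ of its geometric cocharacter group. We use the places $v$ which split completely in its splitting field, omitting finitely many. By the Cartan decomposition, $G(F_v)$ is generated by $K_v$ and the elements $\lambda(\varpi_v)$, where $\lambda\in\Sigma$ and $\varpi_v$ is a uniformizer.

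We claim that $G(F_v)\ne H(F_v)K_v$. Since $[H]$ is compact, $H^\circ$ has no non-trivial $F$-character. By Chevalley's theorem, applied with a tensor power, $H$ is then the stabilizer of a vector in a representation of $G$. If the claim failed, this vector would have a bounded orbit under $G(F_v)$. A bounded polynomial is constant, so every root subgroup would fix the vector. This contradicts $G^{\der}\not\subset H$.

Hence some double coset $K_v\lambda(\varpi_v)K_v$ with $\lambda\in\Sigma$ is not contained in $H(F_v)K_v$. Let $\phi_v^*$ be its characteristic function, and let $\sigma_v^2$ be the variance of $\hat\phi_v$ for $\mu_v$. The function $\Phi':=R(\phi_v)\Phi-\mu_v(\hat\phi_v)\Phi$ vanishes on $H(F_v)K_v$. It is non-negative, and is at least one on the rest of $\supp\phi_v^*$. Therefore
\begin{equation}\label{e:variance}
\sigma_v^2=\frac{\langle\Phi',R(\phi_v)\Phi\rangle}{\|\Phi\|^2}=(R(\phi_v^*)\Phi')(1)\ge\|\phi_v\|_1-\mu_v(\hat\phi_v)\ge1 .
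\end{equation}
Put $\psi_v:=\sigma_v^{-1}(\phi_v-\mu_v(\hat\phi_v)\mathbf 1_{K_v})$. The functions $\hat\psi_v$ have mean zero and are orthonormal for the product of the $\mu_v$.

Let $T$ consist of our places with $q_v\le X:=d(\tau)^{3\eta}$ and $\tau_v$ trivial. By the Chebotarev density theorem, $d(\tau)^\eta\le|T|\ll X$. A convolution of at most four of the functions $\psi_v,\psi_v^*$ has $Q$, $\|\cdot\|_1$ and $\|\cdot\|_\infty$ bounded by a fixed power of $X$. So we can choose $\eta$ small enough that the error in \eqref{e:E} is $O(X^{-2})$ for all such convolutions.

The matrix $\big(\mathbb E(\hat\psi_v\overline{\hat\psi_{v'}})\big)_{v,v'\in T}$ then differs from the identity by $O(X^{-2})$ in each entry, so it is invertible. The $\hat\psi_v$ are thus linearly independent on the set of $\pi$ with $w(\pi)>0$. This proves (i).

For (ii) we amplify. On the tempered dual we have $|\hat\phi_v|\ll\|\phi_v\|_1^{1/2}$ uniformly in $v$, by Macdonald's formula for the Satake transform (see \cite{Gro98}). Also $\|\phi_v\|_1\ge q_v$, because $\lambda$ is not central. By \eqref{e:variance} we get $\sigma_v^2\gg\|\phi_v\|_1$, and so $|\hat\psi_v|\ll1$ on $\supp\mu_v$.

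Given $\pi$, put $\theta_v:=\psi_v$ if $|\hat\psi_v(\pi)|\ge\frac12$, and $\theta_v:=\psi_v*\psi_v^*-\mathbf 1_{K_v}$ otherwise. In both cases $\hat\theta_v$ has mean zero, is uniformly bounded on $\supp\mu_v$, and satisfies $|\hat\theta_v(\pi)|\ge\frac12$. Choose $|\epsilon_v|=1$ with $\epsilon_v\hat\theta_v(\pi)>0$. Expanding the square and using \eqref{e:E},
\[
\frac{w(\pi)}W\cdot\frac{|T|^2}4\le\mathbb E\Big(\Big|\sum_{v\in T}\epsilon_v\hat\theta_v\Big|^2\Big)\ll|T| .
\]
Hence $w(\pi)\ll W/|T|$, which is (ii).
\end{proof}

\subsection{Possible extensions}
Two cases are not covered. If $[H]$ is not compact, then $h_1$ and $h_2$ leave every compact set and the geometric side may need regularization. At a non-compact archimedean place our test function is fixed, so we say nothing about growing spectral parameters there. The exponent $\delta$ is also very small, and for the families which they treat, the works cited in the introduction often give much sharper estimates.

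\end{document}
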